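# The branching law from GL(n+1) to GL(n) over ℝ and ℂ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs of irreducible Casselman–Wallach representations of $GL_{n+1}$ and $GL_n$, over $\mathbb R$ or $\mathbb C$, that admit a nonzero symmetry breaking operator. The criterion is that two explicit bilinear maps, built from the Langlands parameters, have dense image. Over $\mathbb C$ it becomes a two-dimensional version of Weyl's interlacing law. We also prove that algebraic symmetry breaking operators for these groups are automatically continuous.

## 1. Introduction

Let $\mathbb F=\mathbb R$ or $\mathbb C$ and $G_n=GL_n(\mathbb F)$. Let $\pi$ and $\sigma$ be irreducible Casselman–Wallach representations of $G_{n+1}$ and $G_n$. The space $\operatorname{Hom}_{G_n}(\pi,\sigma)$ has dimension at most one [AG, SZ]. The branching problem is to decide when it is nonzero.

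### Previous results

- Weyl's law settles the finite-dimensional case. For generic $\pi$ and $\sigma$ the space is nonzero, by Rankin–Selberg theory [J].
- Ditlevsen and Frahm [DF] constructed an optimally normalized holomorphic family of operators between real principal series. This does not determine the answer for their irreducible subquotients.
- For representations of Arthur type, the conjecture of Gan–Gross–Prasad [GGP] was proved by Chen–Chen [CC] and Boisseau [Bo]. Chen–Chen also proved a necessary condition for all unitary representations.
- For general representations there are necessary conditions on annihilator varieties [GS], stability results under translation [KS2], and an Euler characteristic formula [WZ].
- Over $p$-adic fields, Chan [Ch] solved the problem using Bernstein–Zelevinsky derivatives, and Pattanayak [Pa] turned the solution into an algorithm.

To our knowledge, no criterion for arbitrary irreducible representations was known over $\mathbb R$ or $\mathbb C$.

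### New results

Let the Weil group of $\mathbb F$ act on $\mathbb C^2$ by $z\mapsto\operatorname{diag}(z,\bar z)$ and, for $\mathbb F=\mathbb R$, by $j\mapsto\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For Langlands parameters $\rho_1,\rho_2$ put
$$\mathcal H(\rho_1,\rho_2)=\{\text{equivariant polynomial maps }\mathbb C^2\to\operatorname{Hom}_{\mathbb C}(\rho_1,\rho_2)\}.$$
Its dimension is the order of the pole of $L(s,\rho_1\otimes\rho_2^\vee)$ at $s=0$. Such maps compose pointwise. Write $\rho(s)=\rho\otimes|\cdot|_{\mathbb F}^s$.

**Theorem A.** *Let $\rho,\rho'$ be the Langlands parameters of $\pi,\sigma$. On $\mathcal H(\rho,\rho'(-\frac12))\times\mathcal H(\rho',\rho(-\frac12))$ consider the maps*
$$(\phi,\psi)\mapsto\psi\phi\in\mathcal H(\rho,\rho(-1)),\qquad(\phi,\psi)\mapsto\phi\psi\in\mathcal H(\rho',\rho'(-1)).$$
*Then $\operatorname{Hom}_{G_n}(\pi,\sigma)\ne0$ if and only if each of the two maps has dense image.*

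For generic representations both targets are zero. For $\pi=\operatorname{Sym}^m\mathbb C^2$ on $GL_2(\mathbb R)$, the first target is a line, and the map is onto exactly when $\sigma(x)=x^k$ with $0\le k\le m$.

For $\mathbb F=\mathbb C$, record each summand $z^a\bar z^b$ of $\rho$ as a red point $(a,b)$, and each summand of $\rho'$ as a blue point. Repeated summands count as distinct points. Let $\mathbb N=\{0,1,\dots\}$. For points of different colours write $p\prec q$ if $q-p\in(\frac12,\frac12)+\mathbb N^2$. For points of the same colour write $p\prec q$ if $q-p\in(1,1)+\mathbb N^2$.

**Corollary B (interlacing).** *Over $\mathbb C$, $\operatorname{Hom}_{G_n}(\pi,\sigma)\ne0$ if and only if the following holds for each colour. Let $(p_1,\dots,p_k)$ and $(p'_1,\dots,p'_k)$ be lists of points of that colour, each without repetitions, with $p_i\prec p_i'$. Then there are distinct points $q_1,\dots,q_k$ of the other colour and a permutation $w$ such that $p_i\prec q_i\prec p'_{w(i)}$ for all $i$.*

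**Corollary C.** *For unitary $\pi$ and $\sigma$, the necessary condition of [CC] is also sufficient.*

**Theorem D (automatic continuity).** *Let $\pi,\sigma$ be Casselman–Wallach representations of $G_{n+1},G_n$, not necessarily irreducible. Every linear map between their Harish-Chandra modules that commutes with the Lie algebra and the maximal compact subgroup of $G_n$ extends continuously to $\pi\to\sigma$.*

See [Li, §1.5] for the automatic continuity problem and [FW] for a special case.

Section 3 proves a theorem on Dynkin quivers that expresses dominance of these maps through a complex of sheaves. Section 4 shows that this complex computes symmetry breaking operators. For that we adapt Soergel's method [So, BV] on the parameter spaces of [ABV], using an algebraic form of the shift operators of [DF]. The two products in Theorem A are the moment maps that occur in [GGP] and [BSV].

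## 2. Parameters as quiver representations

Fix representatives $c$ of $\mathbb C/\mathbb Z$. Every parameter is uniquely a sum $\bigoplus_c\rho_c(c)$, where $\rho_c$ is an algebraic representation of the Zariski closure of the Weil group in $GL_2(\mathbb C)$. This closure is the diagonal torus or its normalizer. All constructions below are made separately for each $c$.

Let $V=V(\rho)$ be the underlying space, with torus weight spaces $V^{a,b}$. Give it the filtration $F^k=\bigoplus_{a\ge k}V^{a,b}$ and one further structure:

- for $\mathbb F=\mathbb C$, the filtration $\bar F^k=\bigoplus_{b\ge k}V^{a,b}$;
- for $\mathbb F=\mathbb R$, the involution $\theta$ given by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Isomorphism classes of these data correspond bijectively to parameters [ABV]. Evaluation at $(1,1)$ identifies $\mathcal H(\rho_1,\rho_2)$ with the linear maps preserving the data. Indeed, an equivariant map is determined by this value, and it is polynomial exactly when the value lowers neither $a$ nor $b$.

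View the steps of the filtrations, and the eigenspaces of $\theta$, as arms of inclusions into $V$. This gives a representation of a quiver of type $A$ for $\mathbb C$, and of type $D$ for $\mathbb R$. We take the filtration arms sufficiently long. Eliminating the arms from the standard complex for quiver extensions gives, respectively,
$$\operatorname{Ext}^1(V,W)=\operatorname{Hom}_{\mathbb C}(V,W)/(F^0+\bar F^0),\qquad \operatorname{Ext}^1(V,W)=\operatorname{Hom}_{\mathbb C}(V,W)/(F^0+\operatorname{Hom}^\theta).$$
Twisting by $|\cdot|^{-1}=\det^{-1}$ shifts the filtrations and changes the sign of $\theta$. So the trace pairing gives $\operatorname{Ext}^1(V,W)^*=\operatorname{Hom}(W,V(-1))$.

Put $V=V(\rho)$ and $W=V(\rho'(-\frac12))$. The maps of Theorem A become the following maps on $\operatorname{Hom}(V,W)\times\operatorname{Ext}^1(V,W)^*$:
$$\mu_V(\phi,\psi)=\big(s\mapsto\psi(\phi s)\big)\in\operatorname{Ext}^1(V,V)^*,\qquad\mu_W(\phi,\psi)=\big(s\mapsto\psi(s\phi)\big)\in\operatorname{Ext}^1(W,W)^*.$$

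## 3. A theorem on Dynkin quivers

In this section $V,W$ are arbitrary finite-dimensional modules over a disjoint union of Dynkin quivers. Sheaf functors are derived, and $\omega$ is the dualizing complex.

### 3.1. Statement

Let $\operatorname{Rep}_V$ be the vector space of module structures on the graded space underlying $V$. Choose an affine slice $S_V\cong\operatorname{Ext}^1(V,V)$ through $V$, complementary to the tangent space of its orbit. Define $S_W$ likewise.

For a family $(V_s,W_s)$ over a pointed variety $(S,0)$, let $p:Z\to S$ have fibres $\operatorname{Hom}(V_s,W_s)$. Put $h=\dim Z_0$ and $\mathcal M=p_*\omega_Z[-2h]$. The costalk of $\mathcal M$ at $0$ is one-dimensional and is spanned by the fundamental class of $Z_0$. This class is a morphism from the skyscraper sheaf,
$$c:\delta_0\to\mathcal M.$$

Call the family *essential* if ${}^pH^0(c)\ne0$. Thus it is inessential exactly when $c$ factors through a complex in negative perverse degrees. The condition is analytically local at $0$. It is unchanged if $Z$ is multiplied by a vector space.

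Call $(V,W)$ *left essential* if the family over $S_V$ with $W$ fixed is essential. Define *right essential* using $S_W$. Neither notion depends on the slice. Passing to $(W^*,V^*)$ over the opposite quiver exchanges left with right and $\mu_V$ with $\mu_W$.

**Theorem 3.1.** *The pair $(V,W)$ is both left and right essential if and only if both $\mu_V$ and $\mu_W$ are dominant.*

### 3.2. Tools

**Serre duality.** Let $\tau$ be the Auslander–Reiten translation of the derived category, so that $\operatorname{Hom}(U,U'[1])^*=\operatorname{Hom}(\tau^{-1}U',U)$. We regard $\psi$ as a morphism $\tau^{-1}W\to V$. Then $\mu_V=\psi\circ\tau^{-1}\phi$ and $\mu_W=\phi\psi$.

More generally, consider the map $(\iota,\psi)\mapsto\psi\circ\tau^{-1}\iota$ for $\iota:U\to W$. The annihilator of the image of its differential is
$$\{t:V\to U[1]\ :\ \iota t=0,\ t\psi=0\}.\tag{1}$$

We order the finitely many indecomposable modules so that $\operatorname{Hom}(X,X')=0$ for $X>X'$ and $\operatorname{Ext}^1(X,X')=0$ for $X\le X'$.

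**Transposition.** The variety $Z$ is the kernel of a matrix $d(s):C^0\to C^1$ whose cokernel is $\operatorname{Ext}^1(V_s,W_s)$. Put
$$f(s,\phi,\psi)=\langle\psi,d(s)\phi\rangle,\qquad \Sigma=\{\operatorname{Re}f\ge0\}\subset S\times C^0\times C^{1*},$$
and let $q$ be the projection to $S$. The complements in $\Sigma$ of $\ker d\times C^{1*}$ and of $C^0\times\ker d^t$ are bundles of closed half-spaces, which have no Borel–Moore homology. Hence the complexes $\mathcal M$ for $d$ and for $d^t$ are both shifts of $q_*\omega_\Sigma$.

Suppose $W$ has no injective summand. Then $\tau^{-1}W$ is a module and $\ker d(s)^t=\operatorname{Hom}(\tau^{-1}W,V_s)$. Therefore
$$(V,W)\text{ is left essential}\iff(V^*,(\tau^{-1}W)^*)\text{ is left essential}.\tag{2}$$
This operation exchanges $\phi$ and $\psi$, and preserves the dominance of each of $\mu_V,\mu_W$.

**Weights.** We use mixed Hodge modules [Sa, §4.5], suppressing Tate twists. The complex $\mathcal M$ has weights $\ge0$. There are no nonzero morphisms from a complex of weights $\le0$ to one of weights $\ge1$.

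**Lemma 3.2.** *Let $\mathcal D$ be pure of weight $0$ and lie in a single perverse degree $i_0$. Let $\mathcal N$ have weights $\ge0$. A morphism $\mathcal D\to\mathcal N$ that vanishes on perverse cohomology factors through*
$$\mathcal P=\bigoplus_{i<i_0}\mathsf W_i\,{}^pH^i(\mathcal N)[-i],$$
*where $\mathsf W$ is the weight filtration. The complex $\mathcal P$ is pure of weight $0$, hence semisimple.*

*Proof.* The morphism factors through $\mathcal N'={}^p\tau_{<i_0}\mathcal N$. The $i$-th summand of $\mathcal P$ lifts to ${}^p\tau_{\le i}\mathcal N$, because the obstruction is a morphism to $({}^p\tau_{<i}\mathcal N)[1]$, which has weights $\ge1$. The cone of the resulting map $\mathcal P\to\mathcal N'$ has weights $\ge1$. So $\mathcal D\to\mathcal N'$ lifts to $\mathcal P$. ∎

**Vanishing cycles.** Let $\Phi_g$ be the perverse exact vanishing cycle functor. It commutes with proper direct image. Its stalk at a zero of $g$ is that of $R\Gamma_{\{\operatorname{Re}g\ge0\}}$ [KaS, §§8.6, 10.3].

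### 3.3. Dominant implies essential

**Proposition 3.3.** *If $\mu_V$ is dominant, then $(V,W)$ is left essential.*

*Proof.* Near $0\in S=S_V$, split off an invertible block of $d$ so that $d(0)=0$. For fixed $(\phi,\psi)$, the function $g(s)=f(s,\phi,\psi)$ has differential $\pm\mu_V(\phi,\psi)$ at $0$. Restriction to $S\times\{(\phi,\psi)\}$ gives
$$\mathcal M\cong q_*R\Gamma_\Sigma\, q^*\omega_S\to R\Gamma_{\{\operatorname{Re}g\ge0\}}\omega_S\to\omega_S.$$
The composite is an isomorphism on costalks at $0$, because $\Sigma$ contains the whole fibre over $0$.

Suppose $c$ factors through a complex $\mathcal P$ in negative perverse degrees. By dominance we may choose $dg_0$ to be a generic covector. Then $\Phi_g\mathbb D\mathcal P$ is locally supported at $0$, and it lies in positive degrees. Hence $H^0(R\Gamma_{\{\operatorname{Re}g\ge0\}}\mathbb D\mathcal P)_0=0$. This says that every morphism $\mathcal P\to R\Gamma_{\{\operatorname{Re}g\ge0\}}\omega_S$ vanishes near $0$, a contradiction. ∎

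### 3.4. Two consequences of being essential

For an object $X$ of the derived category and $x\in\operatorname{Ext}^1(V,V)^*$, define a bilinear form
$$b_x^X:\operatorname{Hom}(X,V[1])\times\operatorname{Hom}(V,X)\to\mathbb C,\qquad(\beta,\alpha)\mapsto x(\beta\alpha).$$

**Lemma 3.4.** *Suppose $(V,W)$ is left essential and $W$ has no injective summand. For generic $\phi,\psi$, every module $X$ and every $x$,*
$$\operatorname{rk}b_x^{X[1]}\le\operatorname{rk}\operatorname{Hom}(X,\phi),\qquad\operatorname{rk}b_x^X\le\operatorname{rk}\operatorname{Hom}(\psi,X).$$

*Proof.* By (2) it suffices to prove the first inequality. Let $\mathcal K$ be the closure of the set of kernels of generic $\phi$ in the Grassmannian of submodules of $V$. Let $\Gamma\subset Z_0\times\mathcal K$ be the closure of the graph of $\phi\mapsto\ker\phi$. For $N\in\mathcal K$, let $E_N\subset\operatorname{Rep}_V$ consist of the tuples of maps with image in $N$. View $x$ as a conormal vector to the orbit of $V$.

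We claim that $x$ vanishes on some $E_N$. Suppose not, and extend the family $Z$ over $\operatorname{Rep}_V$. The variety
$$\tilde Z=\{(\phi,N,s):(\phi,N)\in\Gamma,\ s\in E_N\}$$
maps properly to $Z$ by $(\phi,N,s)\mapsto(V+s,\phi)$. Since $\Gamma\to Z_0$ is birational, $c$ factors through the direct image $\tilde{\mathcal M}$ of $\omega_{\tilde Z}[-2h]$.

Near $V$, the space $\operatorname{Rep}_V$ is the product of the orbit and $S_V$, compatibly with $Z$. Let $g$ be the projection to $S_V$ followed by $x$. The complex $\tilde{\mathcal M}$ is obtained by pulling a complex back from $\mathcal K$ to the vector bundle with fibres $E_N$, and then taking a proper direct image. Near the zero section, $g$ is submersive along every fibre of that bundle. Hence $\Phi_g\tilde{\mathcal M}=0$ near $V$.

It follows that $\Phi_x(c)=0$ on $S_V$. But ${}^pH^0(c)$ is injective, $\Phi_x$ is exact, and $\Phi_x\delta_0=\delta_0$. This contradiction proves the claim.

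Choose $N$ with $x(E_N)=0$. Then $\operatorname{Hom}(X,N)$ lies in the left kernel of $b_x^{X[1]}$. By semicontinuity its dimension is at least $\dim\operatorname{Hom}(X,\ker\phi)$. ∎

**Lemma 3.5.** *Let $I$ be a module. Suppose that the image of a generic $\phi:V\to W$ lies in exactly one submodule with the dimension vector of $I$, and that this submodule is isomorphic to $I$. If $(V,W)$ is left essential, so is $(V,I)$.*

*Proof.* The submodules of $W$ isomorphic to $I$ form an irreducible variety. Choose a dense open subset $\Xi$ on which the universal submodule is trivial, and let $\bar\Xi$ be its closure in the Grassmannian. The variety
$$\bar Z=\{(s,I',\phi):s\in S_V,\ I'\in\bar\Xi,\ \phi\in\operatorname{Hom}(V_s,I')\}$$
maps properly to $Z$. It contains $Z_I\times\Xi$ as an open subset, where $Z_I$ is the family for $(V,I)$. By hypothesis, a generic point of $Z_0$ has a single preimage, and that preimage lies in this open subset. In particular $h=\dim\operatorname{Hom}(V,I)+\dim\Xi$.

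Suppose $(V,I)$ is not left essential. By Lemma 3.2 its class factors as $\delta_0\to\mathcal P\to\mathcal M_I$, with $\mathcal P$ pure of weight $0$ and in negative perverse degrees. Multiplying by $[\Xi]$ gives a morphism $\mathcal P\to p_*\omega_{Z_I\times\Xi}[-2h]$.

This morphism lifts to $p_*\omega_{\bar Z}[-2h]$. Indeed, the obstruction is a morphism to $p_*\omega_{\bar Z\setminus(Z_I\times\Xi)}[1-2h]$, which has weights $\ge1$. Push the lift forward to $Z$. The composite $\delta_0\to\mathcal P\to\mathcal M$ agrees with $[Z_0]$ on a dense open subset of $Z_0$, so it equals $c$. Thus $(V,W)$ is not left essential. ∎

### 3.5. Essential implies dominant

Take $(\phi,\psi)$ generic and put $x_0=\mu_V(\phi,\psi)$. Then
$$b_{x_0}^X(\beta,\alpha)=\langle\phi\beta,\alpha\psi\rangle,\tag{3}$$
where the bracket is the perfect Serre pairing. Call $X$ *good* if $b_{x_0}^X$ has maximal rank among all the $b_x^X$.

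In a linear space of bilinear forms, the left and right kernels of a form of maximal rank are orthogonal for every form in the space. Therefore
$$X\text{ good},\quad\phi\beta=0,\quad\alpha\psi=0\quad\Longrightarrow\quad\beta\alpha=0.\tag{4}$$

**Lemma 3.6.** *Suppose $\mu_W$ is dominant.*

(a) *Let $U\xrightarrow{\iota}W\xrightarrow{\varpi}C\xrightarrow{\partial}U[1]$ be a triangle with $\varpi\phi=0$. Every $t$ in the space (1) equals $\partial\alpha$ for some $\alpha:V\to C$ with $\alpha\psi=0$.*

(b) *If $X$ and $X[1]$ are good for all modules $X$, then $\mu_V$ is dominant.*

*Proof.* (a) Since $\iota t=0$, we can write $t=\partial\alpha$. Since $t\psi=0$, we have $\alpha\psi=\varpi y$ for some $y:\tau^{-1}W\to W$. The differential of $\mu_W$ is onto, so $y=\phi\psi'+\phi'\psi$ for some $\phi',\psi'$. Replace $\alpha$ by $\alpha-\varpi\phi'$.

(b) Apply (a) with $\iota=\phi$. The cone is $\operatorname{coker}\phi\oplus(\ker\phi)[1]$, so (4) shows that the space (1) is zero. ∎

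**Proposition 3.7.** *If $(V,W)$ is left essential and $\mu_W$ is dominant, then $\mu_V$ is dominant.*

*Proof.* Deleting the injective summands of $W$ preserves the hypotheses and the image of $\mu_V$, so assume there are none. We show that every module is good. The symmetry (2) then shows that every shifted module $X[1]$ is good, and Lemma 3.6(b) finishes the proof.

Write $\operatorname{coker}\phi=Y_1\oplus\dots\oplus Y_r$, with isotypic summands in increasing order. Put $I_j=\ker(W\to Y_{\le j})$. Thus $I_0=W$ and $I_r=\operatorname{im}\phi$. The isomorphism classes of these modules are constant for generic $\phi$, and no $I_j$ has an injective summand. Factor $\phi=\iota_j\phi_j$ through $I_j$, and put $\psi_j=\psi\circ\tau^{-1}\iota_j$. Then $x_0=\mu_V(\phi_j,\psi_j)$ for every $j$.

*Step 1: the pair $(\phi_j,\iota_j)$ may be taken generic.* Consider the irreducible variety of pairs $(I',\phi)$ with $\operatorname{im}\phi\subset I'\subset W$ and $I'\cong I_j$. The point $(I_j,\phi)$ is isolated in its fibre over $\operatorname{Hom}(V,W)$, because the tangent space to the fibre lies in $\operatorname{Hom}(Y_{>j},Y_{\le j})=0$. So the variety has dimension $\dim\operatorname{Hom}(V,W)$, and the pairs we constructed are dense in it.

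*Step 2: each $(V,I_j)$ is left essential.* Write $Y_j=X^{\oplus m}$ with $X$ indecomposable. Let $Y'$ be a quotient of $\operatorname{coker}\phi_{j-1}=Y_{\ge j}$ with the dimension vector of $Y_j$. The Euler form gives
$$\dim\operatorname{Hom}(Y',X)\ge m=\dim\operatorname{Hom}(Y_{\ge j},X).$$
So the projection to $Y_j$ factors through $Y'$, and the two quotients coincide. Lemma 3.5 therefore applies to $I_j\subset I_{j-1}$, and Step 2 follows by induction.

*Step 3: a criterion for goodness.* Suppose $\psi_j$ is generic and $X$ is a module with $\operatorname{Ext}^1(X,Y_{>j})=0$. Then $\operatorname{Ext}^1(X,\phi_j)$ is onto. By (3), $b_{x_0}^X$ has the same rank as $\operatorname{Hom}(\psi_j,X)$. By Step 2 and Lemma 3.4, $X$ is good.

*Step 4: every $\psi_j$ is generic.* This holds for $j=0$. Suppose it holds for all indices less than $j$. By Step 3, the modules $Y_1,\dots,Y_j$ are good.

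Let $\partial_k:Y_k\to V[1]$ be the components of the connecting map of the cone of $\phi$. They satisfy $\phi\partial_k=0$. Comparing this triangle with $I_j\to W\to Y_{\le j}$ shows that the connecting map of the latter has components $\phi_j\partial_k$.

By Lemma 3.6(a), every element of the space (1) for $\iota_j$ has the form
$$t=\sum_{k\le j}\phi_j\partial_k\alpha_k,\qquad\alpha_k\psi=0.$$
It vanishes by (4). So $(\iota_j,\psi)\mapsto\psi_j$ is dominant, and Step 1 shows that $\psi_j$ is generic.

Finally, Step 3 with $j=r$ shows that every module is good. ∎

*Proof of Theorem 3.1.* One direction is Proposition 3.3 and its dual. For the other, induct on $\dim V+\dim W$. Let $X$ be the largest indecomposable summand of $V\oplus W$.

Suppose $X$ is not a summand of $W$. Then $V=V'\oplus X$ with $\operatorname{Hom}(X,W)=0$. Near $0\in S_W$ the families $Z$ for $V$ and $V'$ agree, so $(V',W)$ is right essential. They also agree over $S_{V'}\subset S_V$. So the class for $(V,W)$ factors through the class for $(V',W)$, and $(V',W)$ is left essential. By induction $\mu_W$ is dominant for $(V',W)$, hence for $(V,W)$. Proposition 3.7 gives dominance of $\mu_V$.

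Otherwise $X$ is a summand of $W$ with $\operatorname{Ext}^1(V,X)=0$. Deleting it changes both families locally by a vector space factor. By induction $\mu_V$ is dominant, and the dual of Proposition 3.7 gives dominance of $\mu_W$. ∎

## 4. Projective modules and their periods

### 4.1. Setting

Let $G=G_{n+1}\times G_n$, with complexified Lie algebra $\mathfrak g$ and maximal compact subgroup $K$. Let $H$ be the diagonal copy of $G_n$. For a $(\mathfrak g,K)$-module $M$, let $B(M)$ be its space of $(\mathfrak h,K\cap H)$-coinvariants. The functor $B$ is right exact.

A pair $w=(\rho,\rho')$ gives the simple module $L_w$ underlying $\pi\boxtimes\sigma^\vee$, and a standard module $I_w$. We record its infinitesimal character $\lambda$ by the *red entries*, which are those of $\pi$, and the *blue entries*, which are those of $\sigma$. There is one list of each colour for each embedding $\mathbb F\to\mathbb C$.

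Let $R_\lambda$ be the completion of the centre of $U(\mathfrak g)$ at $\lambda$. We allow finitely generated modules over the correspondingly completed enveloping algebra. Simple modules then have projective covers.

Fix the spaces underlying $V$ and $W$, together with their involutions in the real case. Define:

- $\mathcal X$, the variety of filtrations on them with jumps prescribed by $\lambda$;
- $\check K$, the product of their automorphism groups, with maximal torus $T$;
- $\mathsf H$, the space of linear maps $V\to W$, commuting with $\theta$ in the real case.

Parameters correspond to $\check K$-orbits $O_w\subset\mathcal X$, and the stabilizers are connected. In the real case there is one such $\mathcal X$ for each signature of the involutions, and all signatures are included. The stack $\mathcal X/\check K$ is open in the stack of pairs of quiver representations. The maps preserving the filtrations form the family $Z\subset\mathcal X\times\mathsf H$ of Section 3.

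From now on cohomology has complex coefficients and is completed with respect to degree. Put
$$R=H_T^*(\mathrm{pt})=\mathbb C[[t_1,\dots,t_{n+1},t_1',\dots,t_n']],\qquad A=H_{\check K}^*(\mathrm{pt})\subset R.$$
The ring $R_\lambda$ acts on $H_{\check K}^*(\mathcal X,-)$ through the Chern roots of the graded pieces of the filtrations. A $T$-fixed point $e$ is a pair of tuples of characters $(\chi_i),(\chi'_j)$. Let $I_R(e)$ be the principal series over $R$ induced from the characters $\chi_i|\cdot|^{t_i}$ and $(\chi'_j|\cdot|^{t_j'})^{-1}$.

We use the following facts about translation functors [BG, So, V1, V2].

**(T1)** They are exact and biadjoint, and successive translations onto walls compose. Translation from a regular infinitesimal character onto walls sends $L_x$ either to zero or to the simple module whose parameter is obtained by moving the entries. Every simple module arises in this way. A module of maximal Gelfand–Kirillov dimension is not killed.

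**(T2)** For a wall $s$ of a regular $\lambda$, we have $\Theta^{\rm on}\Theta^{\rm out}\cong R_\lambda\otimes_{R_\lambda^s}\mathrm{Id}$.

**(T3)** Put $\Theta_s=\Theta^{\rm out}\Theta^{\rm on}$. If the two entries defining $s$ belong to different summands of $w$, then $[\Theta_sI_w]=[I_w]+[I_{sw}]$, where $sw$ exchanges them. If they belong to one two-dimensional summand, then $[\Theta_sI_w]$ is the sum of the two standard classes obtained by splitting that summand into two lines of opposite $\theta$-sign.

We also use Rankin–Selberg theory [J, §2]. For $\mathbb F=\mathbb R$ compare [DF, Theorem A].

**(RS)** On the smooth principal series with parameters $(t,t')$, let $\Psi$ be the integral over $N_n\backslash G_n$ of the product of the two Whittaker functions. Its quotient by $\prod_{i,j}L(\frac12+t_i-t_j',\chi_i\chi_j'^{-1})$ is an entire family of continuous $H$-invariant functionals. This family is nonzero wherever the principal series is irreducible.

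By Section 2, the order of the pole of $\Psi$ along $t_i=t_j'$ is therefore the multiplicity of the weight $t_j'-t_i$ in the fibre $Z_e$.

### 4.2. Coinvariants of projectives

Let $P^{\rm sph}=U(\mathfrak g)\otimes_{U(\mathfrak k)}\mathbb C$, and let $D$ be its endomorphism ring. At a regular dominant unramified parameter $e$, the completion $P^0=R\otimes_DP^{\rm sph}$ is projective. By Kostant [Ko] it equals $I_R(e)$.

Call a module *special* if it is obtained from such a $P^0$ by translation functors. It is then projective, is an $R$-linear summand of some $P^0\otimes E$ with $E$ finite-dimensional, and has a filtration by modules $I_R(e)$.

**Lemma 4.1.** *The $R$-module $B(P^0\otimes E)$ is reflexive of rank $\dim E$. For special $P$, the module $B(P)$ is reflexive, and its rank is the length of the principal series filtration.*

*Proof.* By Poincaré–Birkhoff–Witt,
$$\operatorname{gr}B(P^{\rm sph}\otimes E)=(\mathbb C[\mathfrak s]\otimes E)^{K'}.$$
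For $\mathbb R$, the space $\mathfrak s$ consists of the symmetric matrices of size $n+1$, and $K'=O_n(\mathbb C)$. For $\mathbb C$, it consists of all matrices of size $n+1$, and $K'=GL_n(\mathbb C)$.

By classical invariant theory, $\mathbb C[\mathfrak s]^{K'}$ is freely generated by the coefficients of the characteristic polynomials of the matrix and of its $n\times n$ corner. It thus equals $\operatorname{gr}D$. The generic fibre of the quotient map is a free orbit, so the rank is $\dim E$.

Coprime invariants $a,b$ remain coprime in $\mathbb C[\mathfrak s]$. Indeed, their greatest common divisor is a semi-invariant of $O_n$, or of $GL_n$ extended by transposition. These groups have only quadratic characters. So its square is an invariant dividing $a^2$ and $b^2$, and is constant.

Hence $(a,b)$ is a regular sequence on $\mathbb C[\mathfrak s]\otimes E$ and on its invariant summand. That summand is therefore reflexive. Reflexivity passes from $\operatorname{gr}M$ to $M$, by the criterion $\operatorname{codim}\operatorname{Ext}^i(M,D)\ge i+2$ for $i>0$. It also passes to completions and to summands.

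Generically $P^0\otimes E$ is a direct sum of $\dim E$ principal series. Each contributes rank at least one by (RS), hence exactly one. ∎

**Lemma 4.2.** *Let $a$ be an entry occurring once in its list, and let $\Theta$ be the translation lowering it to $a-1$. There is a natural map $b:B\to B\Theta$ with the following properties.*

(a) *On special modules, $b$ is injective, and it becomes bijective after inverting all $t_i-t'_j$. It is bijective if $a-\frac12$ is not an entry of the corresponding list of the other colour.*

(b) *If $a$ is red, then on principal series $\Psi\circ b=\kappa(t)\Psi$, where $\kappa$ is a nonzero meromorphic function of the red variables alone.*

*Proof.* Let $\Omega=\frac n2+\sum E_{ij}\otimes e_{ji}$ act on $M\otimes\mathbb C^{n+1}=(M\otimes\mathbb C^n)\oplus M$. Write $\Omega_{kl}$, $k,l\in\{1,2\}$, for its blocks. Let $\lambda_i$ and $\nu_j$ be the Harish-Chandra variables of $\mathfrak{gl}_{n+1}$ and of its subalgebra $\mathfrak{gl}_n$. On $B(M)$ they are the red and blue variables. Cramer's rule for Capelli determinants [Mo] reads
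$$\big((u-\Omega)^{-1}\big)_{22}=\frac{\prod_j(u+\frac12-\nu_j)}{\prod_i(u-\lambda_i)}.\tag{5}$$

For red $a$, the module $\Theta M$ is a summand of $M\otimes(\mathbb C^{n+1})^*$. Let $b(m)$ be the projection of $m\otimes e_{n+1}^*$, and let $b'$ be contraction with $e_{n+1}$. Apply the automorphism $g\mapsto{}^tg^{-1}$ to (5) and take the residue at the variable $\lambda_a$ belonging to $a$. This shows that $b'b$ is a unit times $\prod_j(\lambda_a-\frac12-\nu_j)$.

For blue $a$, the space $B(\Theta M)$ is the generalized $(a-\frac12)$-eigenspace of $\Omega_{11}$ on $B(M\otimes\mathbb C^n)$. Let $b$ be $\Omega_{12}$ followed by the projection, and let $b'=\Omega_{21}$. The inverse of (5) is the Schur complement
$$u-\Omega_{22}-\Omega_{21}(u-\Omega_{11})^{-1}\Omega_{12}.$$
Its residue shows that $b'b$ is a unit times $\prod_i(\nu_a-\frac12-\lambda_i)$.

On each $I_R(e)$, every factor of these products acts by a unit or by some $\pm(t_i-t_j')$. The latter occurs only if $a-\frac12$ is an entry of the other colour. Wherever $b'b$ is invertible, $b$ is a split injection between torsion-free modules of equal rank, hence is bijective. This proves (a).

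The vector $e_{n+1}^*$ is fixed by $G_n$ and by the upper unipotent group. So the red map $b$ pulls a Whittaker functional back to a multiple $\kappa(t)$ of a Whittaker functional. It therefore multiplies the restrictions of Whittaker functions to $G_n$ by $\kappa(t)$. This gives the identity in (b), and $\kappa\ne0$ by (a). ∎

### 4.3. Projectives and intersection complexes

Assume for the rest of this section that $\lambda$ is regular. Lower the red entries one at a time, starting with the lowest, until those in each class modulo $\mathbb Z$ coincide and lie below all blue entries. Then merge the blue entries in the same way, keeping them above the red ones. Over $\mathbb C$, use the same final values for both embeddings. Call the composite translation $\Theta^\infty$, and put
$$\mathbb V=B\circ\Theta^\infty.$$
Lemma 4.2 gives a natural map $\beta:B\to\mathbb V$.

**The singular category.** At the final infinitesimal character, the simple modules are irreducible principal series, one for each signature. Each contains a $K$-type $\Lambda^q\boxtimes\Lambda^{q'}$ over $\mathbb R$, or the trivial $K$-type over $\mathbb C$.

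For $GL_m(\mathbb R)$, the Harish-Chandra homomorphism identifies $\operatorname{End}(U(\mathfrak g)\otimes_{U(\mathfrak k)}\Lambda^q)$ with the polynomials invariant under $S_q\times S_{m-q}$. On symbols, generators are supplied by $\operatorname{tr}X^k$ and by $X^k$ acting as a derivation on $\Lambda^q$. There are no maps between these modules for different $q$, because the diagonal sign characters in the $\Lambda^q$ are disjoint. The complex case is the usual spherical one.

So the singular category is the category of $A$-modules, with one factor for each signature, and $I_R(e)$ corresponds to $R$. By Lemma 4.1, $B(I_R(e))$ is reflexive of rank one over $R$, hence free. Thus $B$ is this equivalence. In particular $\mathbb V$ is exact, and it takes values in $(R_\lambda\otimes A)$-modules.

**Bott–Samelson objects.** Let $v$ be a $T$-fixed point in a closed orbit. Moving its entries within their chamber makes it unramified. So a translate $P_v$ of some $P^0$ is a projective principal series with $\dim\operatorname{Hom}(P_v,I_w)=\delta_{vw}$. Put
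$$P=\Theta_{s_k}\cdots\Theta_{s_1}P_v.$$

Let $\mathcal Y$ be the variety of galleries of type $(s_1,\dots,s_k)$ in $\mathcal X$ starting at $v$. Put $\tilde{\mathcal X}=\check K\times_{\check K_v}\mathcal Y$, let $m:\tilde{\mathcal X}\to\mathcal X$ be the endpoint map, and put $\mathcal P=m_*\mathbb C$. The principal series filtration of $P$ is indexed by the finite set $\mathcal Y^T$. By (T2) and the projective bundle formula,
$$\mathbb VP\cong R_\lambda\otimes_{R_\lambda^{s_k}}\cdots\otimes_{R_\lambda^{s_2}} R_\lambda\otimes_{R_\lambda^{s_1}}R\cong H_T^*(\mathcal Y)=H_{\check K}^*(\mathcal P).\tag{6}$$

By (T3), $\Theta_s$ acts on the function $w\mapsto\dim\operatorname{Hom}(P,I_w)$ by integration against Euler characteristic along the lines of type $s$. Consequently
$$\dim\operatorname{Hom}(P,I_w)=\chi(m^{-1}(w)).\tag{7}$$

The complex $\mathcal P$ is a sum of shifts of the intersection complexes $IC_w$ of the orbits. These satisfy parity vanishing [LV]. Every orbit closure is the image of some $m$ [RSp].

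**Proposition 4.3.** *The assignment $P\mapsto\mathcal P$ extends to an equivalence between projective modules and finite sums of the $IC_w$, with morphisms $\operatorname{Hom}^*_{\check K}$ of all degrees. It identifies $\mathbb V$ with $H_{\check K}^*$, and the projective cover of $L_w$ with $IC_w$.*

*Proof.* We first show that $\mathbb V$ is fully faithful on Bott–Samelson modules $P,P'$. Let $R$ act through $P'$, and let $\mathfrak m$ be its maximal ideal.

The module $P'/\mathfrak mP'$ is a summand of $(P^0/\mathfrak mP^0)\otimes E$. The associated graded of the latter is free over the coordinate ring of the Kostant–Rallis nilpotent cone, which is a complete intersection [KR]. So each nonzero submodule has maximal Gelfand–Kirillov dimension, and is not killed by $\mathbb V$. The map of free $R$-modules
$$\operatorname{Hom}(P,P')\to\operatorname{Hom}_A(\mathbb VP,\mathbb VP')$$
is therefore injective modulo $\mathfrak m$, hence split injective.

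Its image lies in $\operatorname{Hom}_{R_\lambda\otimes A}(\mathbb VP,\mathbb VP')$. By (7), the source has rank $\sum_{e\in\mathcal Y'^T}\chi(m^{-1}(m'(e)))$. By (6) and localization, so does this Hom space: both numbers count pairs of fixed points with the same endpoint. A direct summand contained in a submodule of the same rank equals it. This proves full faithfulness.

Next, $H_{\check K}^*$ is fully faithful on the complexes $\mathcal P$. Pushing forward and pulling back along the lines of type $s$ is self-adjoint up to shift, compatibly with the self-adjunction of $R_\lambda\otimes_{R_\lambda^s}-$. So we may take the target to be $\mathbb C_{O_v}$. The sheaf morphisms then form the $R$-dual of $H_T^*(m^{-1}(v))$.

Choose a generic cocharacter of $T$ for which $\{v\}$ is a Białynicki-Birula cell of $\mathcal X$. Then $m^{-1}(v)$ is a union of cells of $\tilde{\mathcal X}$, so $H_T^*(\tilde{\mathcal X})\to H_T^*(m^{-1}(v))$ is onto. By localization, its kernel is killed by every $(R_\lambda\otimes R)$-linear map to $H_T^*(v)$. This proves full faithfulness here too.

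Now pass to direct summands. Every $IC_w$ occurs, so by counting every indecomposable projective occurs. By induction on orbit closures, (7) extends to summands: $\dim\operatorname{Hom}(P,I_x)$ is the total dimension of the stalk at $x$. If $IC_w$ corresponds to the cover of $L_x$, it follows that $O_x\subset\bar O_w$. A permutation of a finite poset that weakly lowers every element is the identity. ∎

### 4.4. The period functor

Define
$$\mathbb M(\mathcal P)=H^*_{\check K,Z}(\mathcal X\times\mathsf H,\mathcal P\boxtimes\mathbb C),$$
the cohomology with supports in $Z$. Let $\gamma:\mathbb M(\mathcal P)\to H_{\check K}^*(\mathcal P)$ be the map forgetting supports.

**Lemma 4.4.** *For a Bott–Samelson complex, $\gamma$ is injective and its image is reflexive.*

*Proof.* Filter both sides by the orbits $O_w$. By parity, all connecting maps vanish and the graded pieces are free over $H^*_{\check K_w}(\mathrm{pt})$. On such a piece, $\gamma$ is multiplication by the Euler class of $\mathsf H/Z_w$. This is a product of nonzero weights $t_j'-t_i$, so $\gamma$ is injective.

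It remains to show that every associated prime $\mathfrak q$ of
$$\operatorname{coker}\gamma\otimes_AR=H_T^*\big((\mathcal X\times\mathsf H)\setminus Z,\ \mathcal P\big)$$
has height one.

A maximal torus of $\check K_w$ is defined in $T$ by equating disjoint pairs of variables of the same colour. There is one pair, of opposite $\theta$-signs, for each two-dimensional summand of $w$. By the filtration, $\mathfrak q$ is the ideal of a subtorus $T'$ defined by such equations and one equation $t_i=t_j'$. This settles the complex case. In the real case we must exclude equations between variables of the same colour.

Localize at $\mathfrak q$, which replaces all spaces by their $T'$-fixed loci. The components of $\mathcal X^{T'}$ are products of projective lines. By the decomposition theorem for $\tilde{\mathcal X}^{T'}\to\mathcal X^{T'}$, we may replace $\mathcal P$ by the constant sheaf on a $T$-stable product $C$ of points and lines.

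Exactly one weight of $T'$ occurs in both $V$ and $W$. Its weight spaces $V_1,W_1$ have dimension at most two. The space $\mathsf H^{T'}$ consists of the $\theta$-equivariant maps $V_1\to W_1$, and these are diagonal.

For such a map $\phi$, let $C_\phi\subset C$ be the locus where $\phi$ preserves the filtrations. This condition involves only the flags of $V_1$ and $W_1$. Apart from the unaffected factors, $C_\phi$ is empty, a point, a ruling, two meeting rulings, the graph of an isomorphism, or everything. In every case $H_*(C_\phi)\to H_*(C)$ is injective. So $C\setminus C_\phi$ has only even cohomology.

Now filter by the $T$-orbits in $\mathsf H^{T'}$. The pieces are even, and they are free over $H_{T_\phi}^*(\mathrm{pt})$. So $\mathfrak q$ is the ideal of some stabilizer $T_\phi$. This torus is defined by equations $t_i=t_j'$ with disjoint indices, and these imply no equation between variables of the same colour. ∎

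**Proposition 4.5.** *Under the equivalence of Proposition 4.3, $B\cong\mathbb M$.*

*Proof.* The maps $\beta$ and $\gamma$ are natural and injective. It suffices to show that they have the same image in (6). Both images are reflexive $R$-modules, so we may localize at a height one prime $\mathfrak p$.

Suppose $\mathfrak p$ is not of the form $(t_i-t_j')$. Then $\beta_{\mathfrak p}$ is onto by Lemma 4.2(a). The map $\gamma_{\mathfrak p}$ is also onto, because $Z$ contains the zero section, so that the Euler class of $\mathsf H$ kills $\operatorname{coker}\gamma$.

Now let $\mathfrak p=(t_i-t_j')$. The copies of $R_\lambda$ in (6) act on the fixed galleries through characters that remain distinct modulo $\mathfrak p$. So $P_{\mathfrak p}$ splits into its principal series, and this splitting matches the fixed point decomposition of $H_T^*(\mathcal Y)_{\mathfrak p}$.

Consider the rank one summand of a gallery ending at $e$. Let $k(U)$ denote the multiplicity of the weight $t_j'-t_i$ in a $T$-module $U$. On this summand, the cokernel of $\gamma_{\mathfrak p}$ has length $k(\mathsf H)-k(Z_e)$.

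By (RS), $\Psi$ identifies $B(I_R(e))_{\mathfrak p}$ with $\mathfrak p^{-k(Z_e)}R_{\mathfrak p}$. After all the red lowering steps, every element of $\mathsf H$ preserves the filtrations, so the corresponding lattice is $\mathfrak p^{-k(\mathsf H)}R_{\mathfrak p}$. By Lemma 4.2(b), these steps preserve $\Psi$ up to units of $R_{\mathfrak p}$. The blue steps are isomorphisms by Lemma 4.2(a). So the cokernel of $\beta_{\mathfrak p}$ on this summand also has length $k(\mathsf H)-k(Z_e)$. ∎

## 5. Proofs of the main results

### Theorem D

Continuous symmetry breaking operators are the continuous $H$-invariant functionals on $\pi\mathbin{\hat\otimes}\sigma^\vee$ [KS1, Chapter 5]. Algebraic ones are the functionals on $B(M)$, where $M$ is the Harish-Chandra module of this representation.

By Proposition 4.3 and (T1), $M$ is a quotient of a finite sum of modules $(P^0/\mathfrak m^kP^0)\otimes E$. Globalization is exact, so it suffices to treat these modules.

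Generically, a smooth principal series tensored with $E$ splits into $\dim E$ principal series, by projections that are continuous and meromorphic in the parameters. Compose these projections with $\Psi$ and clear denominators. We obtain holomorphic families of continuous invariant functionals. By Lemma 4.1, they embed $B(P^0\otimes E)$ in $R^{\dim E}$.

By the Artin–Rees lemma, any functional on $B(P^0\otimes E)/\mathfrak m^k$ comes from a functional on $(R/\mathfrak m^{k'})^{\dim E}$ for some $k'$. It is thus a finite combination of Taylor coefficients of these families, so it is continuous. ∎

### Theorem A

By Theorem D we must decide when $B(L_w)\ne0$.

**Regular infinitesimal character.** By right exactness, $B(L_w)$ is the value of $B$ on the projective cover of $L_w$, modulo the images of the non-invertible maps from indecomposable projectives. Put $\mathcal M=p_*\omega_Z[-2\dim Z_w]$ on $\mathcal X$. Proposition 4.5 and Verdier duality give
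$$B(L_w)\cong\operatorname{Hom}^*_{\check K}(IC_w,\mathcal M)/\mathrm{Rad}.\tag{8}$$
Here $\mathrm{Rad}$ is spanned by the composites $IC_w\to IC_x\to\mathcal M$, of any degrees, whose first arrow is not invertible.

Call a complex *$!$-even* if its $!$-restriction to each orbit is a sum of even shifts of constant sheaves. The complex $\mathcal M$ is $!$-even, because $Z$ is a vector bundle over each orbit. So are suitable shifts of the $IC_x$. By parity, morphisms from $IC_x$ to a $!$-even complex extend from any invariant open subset [JMW, §2].

It follows that a morphism from $IC_w$ to a $!$-even complex $\mathcal N$ factors through a sum of shifts of $IC_x$ with $O_x\subset\operatorname{supp}\mathcal N$. Indeed, such a factorization exists near an orbit that is open in the support. Extend both arrows and subtract their composite. The remainder factors through the $!$-restriction to a smaller closed set, and we induct.

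Apply this to the $!$-restriction of $\mathcal M$ to $\bar O_w\setminus O_w$. It shows that (8) can be computed on the complement $\mathcal X'$ of this boundary. On $\mathcal X'$ the numerator is free of rank one over $H^*_{\check K}(O_w)$, generated by the fundamental class
$$c_w:\omega_{O_w}\to\mathcal M.$$
Thus $B(L_w)=0$ exactly when $c_w\in\mathrm{Rad}$. We claim that this happens exactly when $(V,W)$ fails to be left or right essential.

Suppose $c_w\in\mathrm{Rad}$. Some composite through an $IC_x$ with $x\ne w$ is then nonzero on the costalk at $w$. The orbit $x$ differs from $w$ in at least one of the two factors, say the red one. Take the $!$-restriction to $S_V\times\{W\}$. There $IC_x$ becomes a sum of shifts of an intersection complex $\mathcal I$ with no summand supported at $0$. Since $\operatorname{Hom}(\delta_0,\mathcal I[k])=0$ for $k\le0$, the class $c$ factors through negative perverse degrees. So $(V,W)$ is not left essential.

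Conversely, suppose that $(V,W)$ is not left essential, the right case being the same. The class on $S_V\times S_W$ factors through the class on $S_V$, so $c_w$ vanishes on perverse cohomology. Apply Lemma 3.2 on a finite-dimensional approximation to the Borel construction of $\mathcal X'$. It factors $c_w$ through a sum of shifts of the $IC_x$ in lower perverse degrees. Hence $c_w\in\mathrm{Rad}$.

The claim and Theorem 3.1 prove Theorem A for regular infinitesimal character.

**Singular infinitesimal character.** For each embedding, order all red and blue entries by real part, breaking ties arbitrarily, and raise the $k$-th entry by $k$. The result is regular. Lower the entries back one at a time, starting with the lowest, and call the composite translation $\Theta$.

No entry crosses an entry of the other colour. By Lemma 4.2(a), $B\cong B\Theta$ on projectives, and hence on all modules. By (T1), $B(L_w)\ne0$ if and only if $B(L_x)\ne0$ for some regular $x$ whose filtrations refine those of $w$.

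Refinement does not change the spaces of $\phi$ and $\psi$, or their products. The two targets for $x$ contain those for $w$. They are conormal spaces to orbits, so equality holds when $O_x$ is open in the preimage of $O_w$. Hence both maps are dominant for $w$ if and only if they are dominant for some such $x$. ∎

### Corollary B

Over $\mathbb C$, the four spaces in Theorem A are the spaces of matrices supported on the relation $\prec$. By the Cauchy–Binet formula, the interlacing condition says that every minor which is not identically zero on a target is not identically zero on the image. So the condition is necessary.

Conversely, assume the condition and induct on the number of points. The condition survives deletion of a maximal point, which by symmetry we may take to be red. By induction $\mu_W$ is dominant.

We have $\tau V=V(-1)$, so $b_x^X$ is the map induced by $x:V\to V(-1)$ on the functor $\operatorname{Hom}(X,-[1])$. The indecomposable modules in type $A$ are intervals. For them and their shifts, this functor is zero or one of
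$$F^a\cap\bar F^b,\qquad V/(F^a+\bar F^b),\qquad F^a/F^b,\qquad\bar F^a/\bar F^b.$$
Each of these has a basis indexed by a subset of the points. So $b_x^X$ is a submatrix of $x$, and the condition on minors makes every $X$ good. Lemma 3.6(b) gives dominance of $\mu_V$. ∎

### Corollary C

The parameter of a unitary representation is a sum of strings
$$\delta_i\big(\alpha_i-\tfrac{d_i-1}2\big)\oplus\delta_i\big(\alpha_i-\tfrac{d_i-3}2\big)\oplus\dots\oplus\delta_i\big(\alpha_i+\tfrac{d_i-1}2\big),$$
with $\delta_i$ bounded and $-\frac12<\alpha_i<\frac12$; see [CC, §3]. These strings define an action of $\mathfrak{sl}_2$, whose raising operator is a constant element $e\in\mathcal H(\rho,\rho(-1))$.

Polynomial maps cannot lower real exponents. So a component of $\mathcal H(\rho,\rho(-1))$ from string $i$ to string $j$ has $\mathfrak{sl}_2$-weight at least $2+2(\alpha_i-\alpha_j)>0$. Since $\operatorname{ad}e$ maps onto the positive weight spaces, it maps $\mathcal H(\rho,\rho)$ onto $\mathcal H(\rho,\rho(-1))$. Thus $e$ has a dense orbit under the units of $\mathcal H(\rho,\rho)$. The same holds for the raising operator $e'$ of $\rho'$.

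The condition of [CC] interleaves the strings of $\rho$ and $\rho'$ into strings of step $\frac12$ whose terms alternate between $\rho$ and $\rho'$. Raising by one step along these strings defines $\phi$ and $\psi$ with $\psi\phi=e$ and $\phi\psi=e'$. The images of the two maps of Theorem A are stable under conjugation, so both are dense. ∎
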